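\documentclass{article}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Example}{Example}[section]
\newtheorem{Remark}{Remark}[section]
\newenvironment{Proof}[1][Proof]{\par\noindent\textbf{#1.} }{\hfill$\square$\par\medskip}

\newcommand{\per}{\mathrm{per}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\kos}{/\!\!/}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cU}{\mathcal U}

\title{Quillen's Conjecture for Cotangent Complexes\\ of Odd Dimension in Characteristic Zero}
\author{Claude}
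\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The flat dimension of the cotangent complex $L_{S/R}$ is a basic measure of the singularity of a homomorphism $\varphi:R\to S$ of commutative Noetherian rings. It is the largest $q$ for which the Andr\'e--Quillen homology functor $D_q(S/R,-)$ is nonzero. It is at most one exactly when $\varphi$ is locally complete intersection \cite{Av99}. The homomorphisms for which it is at most two are called quasi-complete intersections \cite{AHS}. In 1970 Quillen conjectured that no larger finite value occurs; see \cite[5.6]{Q}, and \cite{Av99} for the formulation without finite type hypotheses. Our goal is to prove this conjecture for all odd values of the dimension in characteristic zero, with no further hypothesis on $R$, $S$ or $\varphi$.

\medskip\noindent
The results are as follows. All rings in these statements are commutative and Noetherian, and contain $\mathbb Q$.

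\begin{itemize}
\item If $L_{S/R}$ has finite odd flat dimension, then that dimension is one and $\varphi$ is locally complete intersection. This is Corollary \ref{global}.

\item Vanishing in high even degrees forces vanishing in high odd degrees. If $r\geq2$ and $D_q(S/R,-)=0$ for all even $q\geq 2r$, then $D_q(S/R,-)=0$ for all $q\geq 2r-1$. In particular, $\varphi$ is a quasi-complete intersection if and only if $D_4,D_6,D_8,\ldots$ vanish. This is also in Corollary \ref{global}.

\item Both statements come from rigidity along an arithmetic progression. Let $\varphi$ be local, let $l$ be the residue field of $S$, and let $n\geq3$ be odd. If $D_n(S/R,l)\neq0$, then $D_{j(n-1)+2}(S/R,l)\neq0$ for some $j\geq1$. This is Theorem \ref{main}.

\item Quillen's conjecture holds, without restriction on the parity of the dimension, for both factors in any factorization of a local quasi-complete intersection. The precise statement, at the closed point, is Theorem \ref{composite}.
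\end{itemize}

\noindent
This is not the whole of Quillen's conjecture. Apart from the last item, the paper does not decide whether an even dimension greater than two can occur, and it proves nothing in positive characteristic.

\medskip\noindent
The published cases of the conjecture known to us all impose an additional condition on the map or on the rings. When $S$ has finite flat dimension over $R$, it was proved by Avramov and Halperin \cite{AH} in characteristic zero and by Avramov \cite{Av99} in general. Under the same hypothesis, Briggs and Iyengar \cite{BI} showed that the vanishing of a single functor $D_q$ with $q\geq1$ suffices. The conjecture is also known when one of the rings is locally a complete intersection \cite{Av99}, for finite complete intersection dimension \cite{So}, and for algebra retracts \cite{AI}. We recover the characteristic zero cases of finite flat dimension and of retracts in Section \ref{comparison}.

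\medskip\noindent
Here is the idea of the proof. Suppose that $D_n\neq0$ and that the groups $D_{j(n-1)+2}$ vanish. Then $S$ deforms over a polynomial ring $k[z]$, where $z$ has homological degree $n-1$. The total algebra of the deformation has homology $S[z]$, yet $z$ is decomposable in it relative to $R$. To reach a contradiction we kill the generators of lower degree one at a time, and show that $z$ never becomes nilpotent. The danger is that some fractional power of $z$ appears along the way. Such a class would give a nontrivial idempotent after a root of $z$ is adjoined and inverted. That idempotent would descend through all the preceding steps to the local ring $S$, which has none.

\medskip\noindent
Several techniques come from earlier work. Theorem \ref{mapping} extends the nilpotence statement that follows from the mapping theorem of F\'elix and Halperin \cite{FH}, which was brought into local algebra in \cite{AH}. The use of a Noetherian enveloping algebra acting on the homology of a fiber is familiar from the holonomy representation in rational homotopy theory \cite{FHT}. The closest precedent for Sections \ref{definitions} and \ref{covers} is Mathew's construction of residue fields for Noetherian rational $E_\infty$-rings \cite{M}. He also kills classes successively, and controls idempotents and nilpotence by descent. Lemma \ref{oddvariable} compares a tower of derived quotients with the tower of ordinary quotients by showing that the difference is pro-zero. This is the method used to compare derived and ordinary completion by Greenlees and May \cite{GM} and by Carlsson \cite[Section 4]{C}. We prove directly the forms of these arguments that we need.

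\medskip\noindent
Section 2 collects preliminary material on dg algebras, Andr\'e--Quillen homology and acyclic closures. Section 3 defines the connectedness condition used in the proof and establishes its behavior under adjunction of variables. In Section 4 we verify the condition for deformations of local rings. Section 5 contains the mapping theorem, and Section 6 the main vanishing theorem. Section 7 treats composites and compares the results with earlier ones, and Section 8 gives examples.

\section{Preliminaries}

\subsection{DG algebras and minimal models}

Throughout, $k$ is a field of characteristic zero. DG algebras are graded-commutative, with differential of degree $-1$. They are concentrated in nonnegative degrees unless we call them $\mathbb Z$-graded. We write $A[X]$ for a semi-free extension of $A$, obtained by successively adjoining polynomial variables of even degree and exterior variables of odd degree. For a cycle $w$ of even degree, $A\kos w$ denotes $A[x]$ with $dx=w$. See \cite{Av98} for these constructions.

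By a \emph{free model} we mean a dg algebra $E=k[W]$ with $H_0(E)=k$, where the variables have positive degrees and there are finitely many in each degree. Its complex of indecomposables is $Q(E)=E_{>0}/(E_{>0})^2$. Taking the linear part of a cycle defines a natural map
\[
h:H_q(E)\longrightarrow H_q(Q(E))\qquad(q>0).
\]
A free model is \emph{minimal} if $Q(E)$ has zero differential. In that case $H(Q(E))=kW$.

\begin{Proposition}\label{models}
The following statements hold.
\begin{enumerate}
\item Every free model $E$ has a surjective quasi-isomorphism onto a minimal free model $k[W]$, which induces an isomorphism $H(Q(E))\cong kW$.
\item Let $C$ be a dg $k$-algebra with $H_0(C)=k$ and with each $H_q(C)$ finite dimensional. There is a quasi-isomorphism $k[V]\to C$ from a minimal free model.
\item In the situation of (2), let $C[Y]$ be a semi-free extension. There are a semi-free extension $k[V][Y]$ and a quasi-isomorphism $k[V][Y]\to C[Y]$ of $k[V]$-algebras which induces an isomorphism $C\otimes_{k[V]}k[V][Y]\cong C[Y]$.
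\end{enumerate}
\end{Proposition}

\begin{Proof}
These facts are standard, and we recall the constructions. If $Q(E)$ has nonzero differential, a change of variables produces two variables with $dv=v'$. Since $k[v,v']\simeq k$, dividing by $(v,v')$ changes neither $H(E)$ nor $H(Q(E))$. Repeating this finitely often in each degree proves (1). For (2), construct a free model for $C$ by adjoining variables, apply (1), and choose a section of the resulting surjective quasi-isomorphism. For (3), treat the variables $y\in Y$ in order. The cycle $dy$ differs by a boundary $db$ from the image of a cycle $c$ in the algebra already constructed. Adjoin a variable with differential $c$ and send it to $y+b$.
\end{Proof}

\subsection{Andr\'e--Quillen homology}

We write $D_q(S/R,N)=H_q(L_{S/R}\otimes^{\mathbf L}_SN)$. These functors commute with localization and filtered colimits, and a composite of ring homomorphisms gives the Jacobi--Zariski exact sequence \cite{An}. We also use the following known results.

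\begin{Proposition}\label{known}
Let $\varphi:R\to S$ be a local homomorphism of Noetherian local $\mathbb Q$-algebras, and let $l$ be the residue field of $S$.
\begin{enumerate}
\item The map $R\to\widehat S$ factors as $R\to R'\to\widehat S$, where $R'$ is complete Noetherian local, the first map is flat with regular closed fiber, and the second is surjective \cite{AFH}. For $q\geq2$ there are isomorphisms $D_q(S/R,l)\cong D_q(\widehat S/R',l)$ \cite[1.7]{Av99}.
\item Suppose that $\varphi$ is surjective. There is a quasi-isomorphism $R[X]\to S$ such that $l\otimes_RR[X]$ is a minimal free model over $l$ \cite[7.2]{Av98}. The set $X_q$ of variables of degree $q$ has cardinality $\dim_lD_q(S/R,l)$ for every $q\geq1$ \cite[9.5]{Q}.
\end{enumerate}
\end{Proposition}

\noindent
The algebra $R[X]$ is called a \emph{minimal model} of $S$ over $R$.

\begin{Lemma}\label{fields}
Let $S$ be Noetherian. If $D_q(S/R,k(\fq))=0$ for all primes $\fq$ of $S$ and all $q\geq q_0$, then $D_q(S/R,-)=0$ for all $q\geq q_0$.
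\end{Lemma}

\begin{Proof}
By filtered colimits and prime filtrations, it suffices to treat the modules $S/\fq$. Suppose that $\fq$ is maximal among the primes for which the assertion fails. Every finitely generated submodule of $T=k(\fq)/(S/\fq)$ has a filtration with quotients $S/\fq'$, where $\fq'\supsetneq\fq$. For $q\geq q_0$, both outer terms of the exact sequence
\[
D_{q+1}(S/R,T)\longrightarrow D_q(S/R,S/\fq)\longrightarrow D_q(S/R,k(\fq))
\]
therefore vanish. This is a contradiction.
\end{Proof}

\subsection{Acyclic closures and their derivations}\label{closures}

Let $B=k[W]$ be a minimal free model. List its variables as $w_1,w_2,\ldots$ in order of nondecreasing degree. The next lemma is a case of Gulliksen's minimality theorem for acyclic closures; see \cite[6.3]{Av98}.

\begin{Lemma}\label{closure}
One can adjoin variables $u_j$ to $B$, with $|u_j|=|w_j|+1$, so that each
\[
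P_j=k[w_1,\ldots,w_j,u_1,\ldots,u_j]
\]
is a dg subalgebra with homology $k$, and $du_j-w_j\in(w_1,\ldots,w_{j-1})P_{j-1}$. Every cycle of positive degree in $\bigcup_jP_j$ lies in the ideal $(W)$.
\end{Lemma}

\begin{Proof}
Suppose that $P_{j-1}$ has been constructed. There is $b\in P_{j-1}$ of degree $|w_j|$ with $db=dw_j$. Write $b=f+b'$, with $f\in k[u_1,\ldots,u_{j-1}]$ and $b'\in(W)$. Both $dw_j$ and $db'$ lie in $(W)^2$, so $df\in(W)^2$. If $f\neq0$, let $u_i$ be the last variable occurring in $f$. Then
\[
df\equiv w_i\,\partial f/\partial u_i\pmod{(w_1,\ldots,w_{i-1})},
\]
which contradicts $df\in(W)^2$. Hence $b\in(W)$. Set $du_j=w_j-b$. Then $P_j=P_{j-1}\otimes_kk[w_j-b,u_j]$ has homology $k$. The last assertion holds because every cycle of positive degree is a boundary, and all boundaries lie in $(W)$.
\end{Proof}

\noindent
Fix $i$, and put $M=k[w_1,\ldots,w_i]$, $U=\{u_1,\ldots,u_i\}$ and $P=P_i=M[U]$. The module of differentials of $P$ over $M$ is semi-free. The map
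\[
\Der_M(P,P)\longrightarrow\Der_M(P,k)
\]
is therefore a surjective quasi-isomorphism. Its target has zero differential and a basis dual to $U$. So $L=H(\Der_M(P,P))$ is a finite dimensional graded Lie algebra, concentrated in negative degrees. It has a basis represented by cycles $\theta_1,\ldots,\theta_i$ such that $\theta_a(u_b)$ has constant term $\delta_{ab}$.

For a dg $M$-module $Y$, the Lie algebra $L$ acts naturally on $H(Y\otimes_MP)$. If $Y$ is a dg $M$-algebra, the action is by $H(Y)$-linear derivations. Let $\cU$ be the enveloping algebra of the even part $L_\ev$, and let $\fa$ be its augmentation ideal. By the Poincar\'e--Birkhoff--Witt theorem, $\cU$ is Noetherian and the enveloping algebra of $L$ is a finite module over it.

Call a graded $\cU$-module \emph{cofinite} if it is finite dimensional in each degree and its graded $k$-dual is finitely generated. Cofinite modules are closed under submodules, quotients and extensions.

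\begin{Lemma}\label{cofinite}
If $H(Y)$ is finite dimensional, then $H(Y\otimes_MP)$ is cofinite.
\end{Lemma}

\begin{Proof}
The functor $-\otimes_MP$ is exact and preserves quasi-isomorphisms, and the resulting long exact sequences are $\cU$-linear. Using the truncations of $Y$, we reduce to $Y=k$. In that case $H(Y\otimes_MP)=k[U]$.

Let $f\in k[U]$ be nonconstant, and let $u_a$ have maximal degree among the variables occurring in $f$. Then $\theta_af=\partial f/\partial u_a\neq0$. Thus $L$ annihilates only the constants. By the graded Nakayama lemma, the dual of $k[U]$ is cyclic over the enveloping algebra of $L$. It is therefore finitely generated over $\cU$.
\end{Proof}

\section{Definitions}\label{definitions}

In Sections \ref{definitions}--\ref{covers}, the field $k$ is algebraically closed.

\begin{Definition}
Let $A$ be a dg $k$-algebra with a cycle $z$ of even degree $m>0$, possibly zero. Regard $A$ as an algebra over the polynomial ring $k[z]$, and set
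\[
A^\per=A\otimes_{k[z]}k[t,t^{-1}],\qquad |t|=2,\quad z\mapsto t^{m/2}.
\]
We call $A$ \emph{$z$-connected} if the commutative ring $H_0(A^\per)$ has no idempotents other than $0$ and $1$. This ring is allowed to be zero.
\end{Definition}

\noindent
By flatness, $H(A^\per)=H(A)\otimes_{k[z]}k[t,t^{-1}]$. The condition thus depends only on the $k[z]$-algebra $H(A)$. Also, $H_0(A^\per)$ is zero exactly when $z$ is nilpotent in $H(A)$. We need to know how idempotents behave when a variable is adjoined. Recall that derivations annihilate idempotents, and that idempotents lift modulo nil ideals.

\begin{Lemma}\label{evenvariable}
Let $A$ be a $\mathbb Z$-graded dg $k$-algebra, and let $A'=A[u]$, where $u$ has even degree. The kernel of $H(A)\to H(A')$ has square zero. Every idempotent of $H_0(A')$ is the image of an idempotent of $H_0(A)$.
\end{Lemma}

\begin{Proof}
Since $k$ has characteristic zero, there is an exact sequence of dg $A$-modules
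\[
0\longrightarrow A\longrightarrow A'\xrightarrow{\ \partial/\partial u\ }\Sigma^{|u|}A'\longrightarrow0.
\]
The kernel in question is the image of the connecting map $\delta$. If $a$ lies in this kernel, then $a\,\delta(b)=\pm\delta(ab)=0$ for all $b\in H(A')$. This proves the first assertion. An idempotent of $H_0(A')$ is annihilated by $\partial/\partial u$, so it lies in the image of $H_0(A)$. By the first assertion it lifts to an idempotent.
\end{Proof}

\begin{Lemma}\label{oddvariable}
Let $A$ be a $\mathbb Z$-graded dg $k$-algebra, put $H=H(A)$, and let $w$ be a cycle of even degree. Suppose that $(0:_Hw^c)=(0:_Hw^{c+1})$ for some $c$. Then every idempotent of $H_0(A\kos w)$ lies in the subring $H/wH$ of $H(A\kos w)$.
\end{Lemma}

\begin{Proof}
Let $\widetilde A=A[s,x]$, where $|s|=|w|$, $ds=0$ and $dx=w-s$. The inclusion $A\to\widetilde A$ is a quasi-isomorphism. The cycle $s$ is a nonzerodivisor homologous to $w$, and $\widetilde A/(s)=A\kos w$.

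For $r\geq1$, the kernel $J$ of $\widetilde A/(s^{r+1})\to\widetilde A/(s^r)$ has square zero. The connecting map $H(\widetilde A/(s^r))\to H(J)$ is therefore a derivation, and so annihilates idempotents. The image of $H(J)$ in $H(\widetilde A/(s^{r+1}))$ also has square zero. It follows that an idempotent $e\in H_0(\widetilde A/(s))$ lifts to an idempotent of $H_0(\widetilde A/(s^r))$ for every $r$.

Suppressing degree shifts, we have exact sequences
\[
0\longrightarrow H/w^rH\longrightarrow H(\widetilde A/(s^r))\longrightarrow(0:_Hw^r)\longrightarrow0.
\]
The projection $\widetilde A/(s^r)\to\widetilde A/(s)$ induces multiplication by $w^{r-1}$ on the right hand terms. For $r=c+1$ this map is zero. Hence $e$ has zero image in $(0:_Hw)$, which is the assertion.
\end{Proof}

\begin{Proposition}\label{step}
Let $A$ be $z$-connected, and let $A'=A[v]$ with $dv=w$, where the class of $w$ is nilpotent in $H(A)$. Then $A'$ is $z$-connected. If $z$ is not nilpotent in $H(A)$, then it is not nilpotent in $H(A')$.
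\end{Proposition}

\begin{Proof}
We have $(A')^\per=A^\per[v]$. If $w$ has odd degree, apply Lemma \ref{evenvariable} to $A^\per$. If $w$ has even degree, put $H=H(A^\per)$. The ideal $wH$ is nilpotent, so Lemma \ref{oddvariable} applies. Every idempotent of $H_0(A^\per[v])$ then lies in $H/wH$ and lifts to $H$. In both cases the kernel of $H(A^\per)\to H(A^\per[v])$ is nilpotent, so the second ring is nonzero whenever the first is.
\end{Proof}

\section{The case of rings}

In the application, the homology of our dg algebra will be a polynomial ring over a local ring. We show here that connectedness survives passage to the Koszul complex on the maximal ideal, although the elements being killed need not be nilpotent.

\begin{Proposition}\label{koszul}
Let $(R,\fm)$ be a complete Noetherian local ring with coefficient field $k$, and let $C$ be the Koszul complex on generators $a_1,\ldots,a_e$ of $\fm$. Let $B$ be a dg $R$-algebra with a cycle $z$ of positive even degree. Suppose that $H(B)$ is the polynomial ring $S[z]$, where $S$ is a nonzero quotient of $R$. Then $B'=B\otimes_RC$ has the following properties.
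\begin{enumerate}
\item $H_0(B')=k$, and $H(B')$ is a finitely generated $k[z]$-module.
\item $B'$ is $z$-connected, and $z$ is not nilpotent in $H(B')$.
\end{enumerate}
\end{Proposition}

\begin{Proof}
Put $K_0=B$ and $K_i=K_{i-1}\kos a_i$, so that $K_e=B'$. The long exact sequences show that each $H(K_i)$ is finitely generated over $R[z]$. The ideal $\fm$ annihilates $H(K_e)$, and $H_0(K_e)=S/\fm S=k$. This proves (1).

Each $T_i=H_0(K_i^\per)$ is a commutative $R$-algebra which is finite as a module. Since $R$ is complete, $T_i$ is a finite product of local rings. We show by induction that $T_i$ is local and nonzero, starting from $T_0=S$. The module $H(K_{i-1}^\per)$ is Noetherian over $R[t,t^{-1}]$, so Lemma \ref{oddvariable} applies to $a_i$. It shows that all idempotents of $T_i$ lie in the subring $T_{i-1}/a_iT_{i-1}$. This subring is local, and is nonzero by Nakayama's lemma. Hence $T_i$ is nonzero and has no nontrivial idempotent, so it is local. The case $i=e$ gives (2).
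\end{Proof}

\section{A mapping theorem}\label{covers}

The purpose of this section is to prove the following statement.

\begin{Theorem}\label{mapping}
Let $B=k[W]$ be a minimal free model, and let $z$ be a cycle of even degree $m>0$. Suppose that $H(B)$ is finitely generated over $k[z]$ and that $B$ is $z$-connected. Let $w_1,\ldots,w_s$ be the variables of degree less than $m$, in order of nondecreasing degree, and put $B_i=B/(w_1,\ldots,w_i)$. Then the following hold for $0\leq i\leq s$.
\begin{enumerate}
\item $B_i$ is $z$-connected.
\item If $z$ is not nilpotent in $H(B)$, then it is not nilpotent in $H(B_i)$.
\item Every element of $H_q(B_i)$ with $0<q<m$ is nilpotent.
\end{enumerate}
\end{Theorem}

\noindent
The difficulty is that $H(B_i)$ need not be finitely generated over $k[z]$. The next two lemmas supply a substitute. Fix $i$, keep the notation $M,U,P,L,\cU,\fa$ of Section \ref{closures}, and put
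\[
N=H(B\otimes_MP).
\]
Since $B$ is semi-free over $M$ and $P\simeq k$, there is an isomorphism of $k[z]$-algebras $N\cong H(B_i)$. The elements of $L_\ev$ act on $N$ by $k[z]$-linear derivations which lower degree.

\begin{Lemma}\label{finite}
For each $j$, the $k[z]$-module $N^{(j)}=\{f\in N:\fa^jf=0\}$ is finitely generated.
\end{Lemma}

\begin{Proof}
The homology of $B\kos z$ is finite dimensional, because $H(B)$ is finitely generated over $k[z]$. By Lemma \ref{cofinite}, the middle term of the exact sequence
\[
0\longrightarrow N/zN\longrightarrow H\bigl((B\kos z)\otimes_MP\bigr)\longrightarrow(0:_Nz)\longrightarrow0
\]
is cofinite. So are the two outer terms.

Write $F^r(T)=\Ext^r_\cU(\cU/\fa^j,T)$, computed in graded modules, so that $F^0(N)=N^{(j)}$. If $T$ is cofinite with graded dual $T^\vee$, then $F^r(T)$ is dual to $\Tor_r^\cU(T^\vee,\cU/\fa^j)$. This is finite dimensional, since $T^\vee$ has a resolution by finitely generated free modules and $\cU/\fa^j$ is finite dimensional.

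Multiplication by $z$ on $F^0(N)$ factors as $F^0(N)\to F^0(zN)\to F^0(N)$. The cokernel of the first map embeds in $F^1(0:_Nz)$, and that of the second embeds in $F^0(N/zN)$. Hence $N^{(j)}/zN^{(j)}$ is finite dimensional. The graded Nakayama lemma finishes the proof.
\end{Proof}

\begin{Lemma}\label{integral}
Suppose that $y\in N$ has the least degree among the non-nilpotent homogeneous elements of positive degree. Then $y$ is integral over $k[z]$.
\end{Lemma}

\begin{Proof}
The augmentation $B\to k$ induces a $\cU$-linear map $\varepsilon:N\to H(k\otimes_MP)=k[U]$. It is bijective in degree zero. It vanishes in positive degrees, by the last assertion of Lemma \ref{closure}. Thus $\varepsilon(\fa y)=\fa\,\varepsilon(y)=0$, and so $\fa y$ has no component of degree zero.

The finite dimensional space $\fa y$ is therefore spanned by homogeneous elements of even degree strictly between $0$ and $|y|$. These are nilpotent by the choice of $y$. Hence there is a $c$ such that every product of $c$ elements of $\fa y$ is zero.

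Apply a product of $j$ elements of $L_\ev$ to a power $y^r$, and expand by the Leibniz rule. In a nonzero term, fewer than $c$ of the $r$ factors have been differentiated. For degree reasons, each of them has been differentiated at most $|y|$ times. So $\fa^jy^r=0$ for $j=c|y|$ and all $r$. The subalgebra $k[z,y]$ is then contained in $N^{(j)}$, and by Lemma \ref{finite} it is a finite $k[z]$-module.
\end{Proof}

\begin{Proof}[Proof of Theorem \ref{mapping}]
We first show that (1) implies (3) for the same $i$. Suppose that (3) fails, and choose $y$ as in Lemma \ref{integral}. Its degree $q$ satisfies $0<q<m$, and $q$ is even because odd elements square to zero. There is a homogeneous equation
\begin{equation}\label{equation}
y^r+c_1y^{r-1}+\cdots+c_r=0,\qquad c_j\in zk[z].
\end{equation}
It shows that $\eta=yt^{-q/2}\in H_0(B_i^\per)$ is algebraic over $k$.

The element $\eta$ is not nilpotent. Otherwise $y$ would be nilpotent in $N[z^{-1}]$, since $k[t,t^{-1}]$ is faithfully flat over $k[z,z^{-1}]$. Then $zy$ would be nilpotent in $N$. But (\ref{equation}) gives $y^{r+1}\in zyN$, so $y$ would be nilpotent.

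The minimal polynomial of $\eta$ therefore has a root $\lambda\neq0$. Let $\zeta$ be a primitive $(m/2)$-th root of unity. The substitution $t\mapsto\zeta^{-1}t$ fixes $z$, and so defines a $k$-algebra automorphism of $H_0(B_i^\per)$. It sends $\eta$ to $\zeta^{q/2}\eta$. Hence $\zeta^{q/2}\lambda$ is also a root, and it differs from $\lambda$ because $0<q<m$. Thus $k[\eta]$ contains a nontrivial idempotent, contrary to (1).

Statements (1) and (2) hold for $i=0$. Suppose that they hold for some $i<s$. The variable $w=w_{i+1}$ is a cycle in $B_i$, and its class is nilpotent by (3). Adjoin $v$ with $dv=w$. The projection $B_i[v]\to B_{i+1}$ is a quasi-isomorphism, because $B_i$ is semi-free over $k[w]$ and $k[w,v]\simeq k$. Proposition \ref{step} now gives (1) and (2) for $i+1$.
\end{Proof}

\noindent
The case $z=0$ is the familiar consequence of the mapping theorem of \cite{FH,AH}.

\begin{Corollary}\label{bounded}
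Let $k[V]$ be a minimal free model with finite dimensional homology. For every $q$, each homogeneous class of positive degree in $H(k[V]/(V_{<q}))$ is nilpotent.
\end{Corollary}

\begin{Proof}
Apply Theorem \ref{mapping} with $z=0$, placed in an arbitrarily large even degree.
\end{Proof}

\section{Main vanishing theorem}

We now turn to the main result.

\begin{Theorem}\label{main}
Let $R\to S$ be a local homomorphism of Noetherian local rings, and suppose that the residue field $l$ of $S$ has characteristic zero. Let $n\geq3$ be odd. If
\[
D_{j(n-1)+2}(S/R,l)=0\qquad\text{for all }j\geq1,
\]
then $D_n(S/R,l)=0$.
\end{Theorem}

\noindent
The proof compares two propositions. In both of them, $R$ is a complete Noetherian local ring with algebraically closed coefficient field $k$, and $S$ is a nonzero quotient of $R$. The first says that a polynomial generator of homology cannot be decomposable.

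\begin{Proposition}\label{hurewicz}
Let $B=R[Y]$ be a semi-free extension on variables of positive degree, finitely many in each degree. Suppose that $H(B)$ is the polynomial ring $S[z]$, where $z$ is a cycle of even degree $m>0$. Then $z$ has nonzero image under
\[
H_m(B)\longrightarrow H_m(k\otimes_RB)\xrightarrow{\ h\ }H_m(Q(k\otimes_RB)).
\]
\end{Proposition}

\begin{Proof}
Let $C$ be the Koszul complex on generators of the maximal ideal of $R$. Its homology is finite dimensional, and $H_0(C)=k$. By Proposition \ref{models}, there are a minimal free model $k[V]\simeq C$, a free model $E=k[V][Y]$ quasi-isomorphic to $C[Y]=B\otimes_RC$, and a quasi-isomorphism $E\to k[W]$ onto a minimal free model. Moreover, $k\otimes_{k[V]}E\cong k\otimes_RB$. This gives an exact sequence of complexes
\[
0\longrightarrow kV\longrightarrow Q(E)\longrightarrow Q(k\otimes_RB)\longrightarrow0,
\]
and hence an exact sequence
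\[
kV_m\longrightarrow kW_m\longrightarrow H_m(Q(k\otimes_RB)).
\]
We also write $z$ for a cycle of $k[W]$ representing the image of $z$ in $H(B\otimes_RC)$. If the proposition fails, then its linear part $h(z)\in kW_m$ is the image of some $v\in kV_m$.

The map $k[V]\to k[W]$ induces a map of dg algebras
\[
k[V]/(V_{<m})\longrightarrow k[W]/(W_{<m}).
\]
Neither algebra has a nonzero decomposable element of degree $m$. So $v$ is a cycle in the source which maps to $z$. By Corollary \ref{bounded}, the class of $v$ is nilpotent. Therefore $z$ is nilpotent in $H(k[W]/(W_{<m}))$.

On the other hand, Proposition \ref{koszul} shows that $k[W]$ satisfies the hypotheses of Theorem \ref{mapping}, and that $z$ is not nilpotent in $H(k[W])$. Part (2) of that theorem, with $i=s$, gives a contradiction.
\end{Proof}

\noindent
The second proposition is the usual order by order construction of a deformation.

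\begin{Proposition}\label{deformation}
Let $R[X]$ be a minimal model of $S$ over $R$, and let $m>0$ be even. Suppose that $x\in X_{m+1}$, and that $X_{jm+2}$ is empty for all $j\geq1$. Let $z$ be a new variable of degree $m$. Then $B=R[X,z]$ has a differential $\partial$ making it a semi-free dg $R$-algebra, such that
\[
\partial z=0,\qquad H(B)=S[z],\qquad \partial x=dx+cz
\]
for a unit $c$ of $R$.
\end{Proposition}

\begin{Proof}
Let $\mathcal T=\Der_R(R[X],R[X])$, with differential $[d,-]$. The module of differentials of $R[X]$ over $R$ is semi-free, so $\mathcal T\to\Der_R(R[X],S)$ is a surjective quasi-isomorphism. The component of degree $-q$ of the target is $S^{X_q}$. Hence
\[
H_{-(jm+2)}(\mathcal T)=0\qquad\text{for }j\geq1.
\]
Since $X_{m+2}$ is empty, the derivation $R[X]\to S$ dual to $x$ is a cycle. Lift it to a cycle $\delta_1\in\mathcal T$ of degree $-(m+1)$. The element $c=\delta_1(x)\in R$ maps to $1$ in $S$, so it is a unit.

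Put $\delta_0=d$. We construct derivations $\delta_j$ of the odd degree $-(jm+1)$ such that
\begin{equation}\label{mc}
\sum_{a+b=j}\delta_a\delta_b=0
\end{equation}
for every $j$. This already holds for $j\leq1$. Let $j\geq2$, and suppose that $\delta_0,\ldots,\delta_{j-1}$ have been chosen. The operator
\[
o=\sum_{a=1}^{j-1}\delta_a\delta_{j-a}=\frac12\sum_{a=1}^{j-1}[\delta_a,\delta_{j-a}]
\]
is a derivation of degree $-(jm+2)$. If $\Delta=\sum_{a<j}z^a\delta_a$, then $\Delta^2\equiv z^jo$ modulo $z^{j+1}$. The identity $[\Delta,\Delta^2]=0$ thus gives $[d,o]=0$. So $o=-[d,\delta_j]$ for some $\delta_j$, and this is (\ref{mc}).

Define $\partial=\sum_{j\geq0}z^j\delta_j$, extended $z$-linearly. The sum is finite on each element, and $\partial^2=0$ by (\ref{mc}). For degree reasons $\delta_j(x)=0$ when $j\geq2$, which gives the formula for $\partial x$. Finally, $z$ is a nonzerodivisor and $B/zB=R[X]\simeq S$. The long exact sequence shows that $H_0(B)=S$, and that $z:H_{q-m}(B)\to H_q(B)$ is bijective for all $q>0$. Thus $H(B)=S[z]$.
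\end{Proof}

\begin{Proof}[Proof of Theorem \ref{main}]
Both rings contain $\mathbb Q$. By Proposition \ref{known}(1), we may assume that $R$ is complete and that $R\to S$ is surjective. Write $R=l[[s_1,\ldots,s_e]]/I$, and let $k$ be an algebraic closure of $l$. The ring $k[[s_1,\ldots,s_e]]/(I)$ is local and faithfully flat over $R$, so base change to it takes a minimal model to a minimal model on the same variables. By Proposition \ref{known}(2), we may therefore assume that $l=k$.

Put $m=n-1$, and let $R[X]$ be a minimal model of $S$. By hypothesis, $X_{jm+2}$ is empty for all $j\geq1$. Suppose that there is a variable $x\in X_n$, and let $B$ be the algebra of Proposition \ref{deformation}. By minimality, $dx$ has zero image in $Q(k\otimes_RB)$. The equation $\partial x=dx+cz$ then shows that $z$ is a boundary in $Q(k\otimes_RB)$. This contradicts Proposition \ref{hurewicz}. Hence $X_n$ is empty, and $D_n(S/R,l)=0$.
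\end{Proof}

\begin{Corollary}\label{local}
Let $R\to S$ and $l$ be as in Theorem \ref{main}, and let $r\geq2$. If $D_q(S/R,l)=0$ for all even $q\geq2r$, then $D_q(S/R,l)=0$ for all $q\geq2r-1$.
\end{Corollary}

\begin{Proof}
If $n\geq2r-1$ is odd and $j\geq1$, then $j(n-1)+2$ is even and at least $2r$.
\end{Proof}

\begin{Corollary}\label{global}
Let $\varphi:R\to S$ be a homomorphism of commutative Noetherian rings, where $S$ contains $\mathbb Q$.
\begin{enumerate}
\item If $r\geq2$ and $D_q(S/R,-)=0$ for all even $q\geq2r$, then $D_q(S/R,-)=0$ for all $q\geq2r-1$.
\item If $L_{S/R}$ has finite odd flat dimension $n$, then $n=1$ and $\varphi$ is locally complete intersection.
\end{enumerate}
\end{Corollary}

\begin{Proof}
For (1), apply Corollary \ref{local} to the localization of $\varphi$ at each prime of $S$, and then use Lemma \ref{fields}. If $n\geq3$ in (2), then (1) with $2r=n+1$ gives $D_n(S/R,-)=0$, a contradiction. So $n=1$. The vanishing of $D_2(S/R,-)$ characterizes locally complete intersection homomorphisms \cite[1.2]{Av99}.
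\end{Proof}

\section{Comparison with other results}\label{comparison}

For a local homomorphism $\varphi:R\to S$, with $l$ the residue field of $S$, let $a(\varphi)$ be the least $n\geq0$ such that $D_q(S/R,l)=0$ for all $q>n$. Set $a(\varphi)=\infty$ if there is no such $n$. In characteristic zero, Corollary \ref{local} says that $a(\varphi)$ is never an odd number greater than one. The connecting map of the Jacobi--Zariski sequence changes parity, and this rules out cancellation in the top degree.

\begin{Theorem}\label{composite}
Let $T\xrightarrow{\psi}R\xrightarrow{\varphi}S$ be local homomorphisms of Noetherian local $\mathbb Q$-algebras.
\begin{enumerate}
\item If two of the numbers $a(\psi)$, $a(\varphi)$, $a(\varphi\psi)$ are finite, then so is the third, and
\[
\max\{2,a(\varphi\psi)\}=\max\{2,a(\psi),a(\varphi)\}.
\]
\item Suppose that $a(\varphi\psi)\leq2$. If either $D_q(S/R,l)$ or $D_q(R/T,l)$ vanishes for all large $q$ of one fixed parity, then $a(\psi)\leq2$ and $a(\varphi)\leq2$.
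\end{enumerate}
\end{Theorem}

\begin{Proof}
We use the exact sequence
\[
D_{q+1}(S/R,l)\to D_q(R/T,l)\to D_q(S/T,l)\to D_q(S/R,l)\to D_{q-1}(R/T,l).
\]
It gives the finiteness assertion in (1), and shows that $a(\varphi\psi)\leq b$, where $b=\max\{a(\psi),a(\varphi)\}$. Suppose that $b\geq3$. Then $b$ is even, so $b\geq4$. If $a(\psi)=b$, the nonzero group $D_b(R/T,l)$ embeds in $D_b(S/T,l)$. Otherwise $a(\psi)\leq b-2$, since $b-1$ is odd and at least three. In that case $D_b(S/T,l)$ maps onto the nonzero group $D_b(S/R,l)$. Either way $a(\varphi\psi)=b$, which proves (1).

In (2), the sequence gives $D_q(S/R,l)\cong D_{q-1}(R/T,l)$ for $q\geq4$. So one of the two maps has vanishing homology in all large even degrees. By Corollary \ref{local}, one of $a(\psi)$ and $a(\varphi)$ is finite. Now apply (1).
\end{Proof}

\begin{Remark}\em
When $\varphi\psi$ is the identity, Theorem \ref{composite} gives Quillen's conjecture for local algebra retracts in characteristic zero. That case is due, in all characteristics, to Avramov and Iyengar \cite{AI}.
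\end{Remark}

\begin{Remark}\em
The theorem of Avramov and Halperin \cite{AH} is also a case of the odd dimensional statement. Let $\varphi:R\to S$ be a surjection of Noetherian local $\mathbb Q$-algebras, with $S$ of finite flat dimension over $R$, and suppose that $0<n=a(\varphi)<\infty$. Let $k$ be an algebraic closure of the residue field. The minimal free model $k[X]=k\otimes_RR[X]$ has finite dimensional homology $\Tor^R(k,S)$. Its quotient $k[X]/(X_{<n})=k[X_n]$ has zero differential, so Corollary \ref{bounded} forces $n$ to be odd. Hence $n=1$.
\end{Remark}

\section{Examples}

We close with three examples which locate the role of the hypotheses.

\begin{Example}\em
The surjection $k[[s]]\to k$ has a minimal model with a single variable, of degree one. Thus $D_2=0$ and $D_1\neq0$, and the restriction $n\geq3$ in Theorem \ref{main} is necessary. The surjection $k[s]/(s^2)\to k$ has a minimal model with variables $x_1,x_2$, where $dx_1=s$ and $dx_2=sx_1$. Its cotangent complex has flat dimension two. So the vanishing range in Corollary \ref{global}(1) is optimal for $r=2$.
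\end{Example}

\begin{Example}\em
Theorem \ref{main} fails if $S$ is allowed to be a dg algebra with finite dimensional homology. Let $S=k[y]/(y^2)$, with $y$ of degree $2r>0$. Its minimal model over $k$ is $k[y,x]$ with $dx=y^2$, and the last variable has the odd degree $4r+1$. The deformation $\partial x=y^2-z$ has homology $k[y]$, in which $z=y^2$ is decomposable and not nilpotent. Here $H_0(B^\per)=k\times k$. Proposition \ref{koszul} is what excludes this behavior for rings.
\end{Example}

\begin{Example}\em
In Theorem \ref{mapping}, it would not be enough to assume, in place of $z$-connectedness, that $H(B)$ has only nilpotent classes in degrees between $0$ and $m$. Let
\[
A=k[w,g,y]/(g^2,gy),\qquad |w|=1,\quad|g|=2,\quad|y|=4,\qquad dw=dg=0,\quad dy=gw,
\]
and let $z=y^2$. Then $H(A)$ is finitely generated over $k[z]$, and its quotient by nilpotents is $k[y^2,y^3]$. All classes in degrees $1,\ldots,7$ are nilpotent. The first three variables of a minimal free model $B$ of $A$ are $w,g,y$, and $B_2=B/(w,g)$ maps onto $A/(w,g)=k[y]$. So $y$ is a non-nilpotent class in $H_4(B_2)$. This square root of $z$ is absent from $H(B)$, but it is detected by the idempotents of $H_0(B^\per)=k\times k$.
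\end{Example}

\end{document}
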